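\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\nn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sub}{Sub}

\begin{document}

\title{De Finetti's theorem for projective groups and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
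We classify the stochastic processes indexed by a projective space or a Grassmannian over an infinite field whose law is invariant under the projective group. They are exactly the mixtures of i.i.d.\ processes. In particular, on the projective line, invariance under the three-parameter group of M\"obius maps implies invariance under all permutations. In characteristic other than $2$ we obtain the same classification for split quadrics, Lagrangian Grassmannians, and the other cominuscule flag varieties. We deduce that a projective space has only one invariant random linear order, and we determine all submodules of the permutation modules of these varieties. The proof rests on a limit formula for multiple ergodic averages with rational iterates that holds in every characteristic.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main results}
A family of random variables $(\xi_\omega)_{\omega\in\Omega}$ is \emph{exchangeable} if its law is preserved by every permutation of $\Omega$. When $\Omega$ is infinite, de Finetti's theorem identifies the exchangeable laws with the mixtures of i.i.d.\ laws. The general problem of partial exchangeability \cite{Al} is to describe the laws that are preserved by a given smaller group of permutations.

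The conclusion of de Finetti's theorem survives for several infinite-dimensional groups. Examples are the increasing bijections of $\Q$, by a theorem of Ryll-Nardzewski \cite{RN}, and a large class of oligomorphic groups, by a theorem of Jahel and Tsankov \cite{JT}. In these groups one can fix any finite set of indices and still move any other index to infinitely many places, and the proofs depend on this.

For groups that come from geometry no such freedom is available, and for affine groups the conclusion is false. Processes on $\Z$ that are invariant under translations and dilations were introduced by Furstenberg and Katznelson \cite{FK}. The shift-ergodic ones are i.i.d.\ by a theorem of Jenvey \cite{Je}, but in general nilsystems appear, as shown by Frantzikinakis \cite{Fr04}. Random polynomials appear likewise in the classification of $\mathrm{ASL}_d(\Z)$-invariant processes by Fr\k{a}czyk and Machado \cite{FM}.

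We solve the problem for projective groups, where we find that no algebraic examples remain. Throughout, $K$ is an infinite field, $V$ is a $K$-vector space of finite dimension at least $2$, and $\Sub(V)$ is the set of its proper non-zero subspaces. Random variables take values in a standard Borel space.

\begin{theorem}\label{T:Grass}
If the law of $(\xi_W)_{W\in\Sub(V)}$ is invariant under $\GL(V)$, then it is invariant under every permutation of $\Sub(V)$ that preserves dimensions. In particular, every $\PGL(V)$-invariant process on $\P(V)$, or on a Grassmannian of $V$, is a mixture of i.i.d.\ processes.
\end{theorem}

\begin{remarks}
$\bullet$ There is no ergodicity or mixing hypothesis, and no restriction on the characteristic.

$\bullet$ An element of $\PGL_2(K)$ is determined by the images of three points. We know of no earlier example of a permutation group that satisfies de Finetti's theorem and in which some finite set has trivial pointwise stabilizer. We have not seen the projective case of the problem singled out in print.

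$\bullet$ The statement fails for the affine group of $K^n$: take $\xi_v:=z\,\chi(v)$, with $\chi$ a Haar random character of $K^n$ and $z$ independent and uniform on the circle. It fails over finite fields: take the indicator of a random line in the plane. It also fails for $\PGL_n(\Z)$ acting on $\P^{n-1}(\Q)$: pull back an i.i.d.\ colouring of $\P^{n-1}(\mathbb F_p)$.
\end{remarks}

Let $\mathbf G$ be a split simple group of adjoint type. A maximal parabolic subgroup $\mathbf P$ is \emph{cominuscule} if the simple root that defines it has coefficient $1$ in the highest root. Besides Grassmannians, the varieties $\mathbf G/\mathbf P$ obtained in this way are the split quadrics of dimension at least $3$, the Lagrangian Grassmannians, the spinor varieties, and two exceptional varieties of types $E_6$ and $E_7$.

\begin{theorem}\label{T:comin}
Suppose that $\operatorname{char}K\neq2$ and that $\mathbf P$ is cominuscule. Then every $\mathbf G(K)$-invariant process on $\mathbf G(K)/\mathbf P(K)$ is a mixture of i.i.d.\ processes.
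\end{theorem}

Our first application is to random orders. The \emph{uniform} random order on a set is the one whose restriction to each finite subset is uniformly distributed.

\begin{corollary}\label{C:order}
The uniform order is the only $\PGL(V)$-invariant random linear order on $\P(V)$.
\end{corollary}

The second application is algebraic. For an abelian group $A$, we write $A[\Omega]$ for the group of finite formal combinations of points of $\Omega$ with coefficients in $A$.

\begin{corollary}\label{C:module}
Let $G=\GL(V)$ and let $\Omega$ be a Grassmannian of $V$, or let $G=\mathbf G(K)$ and $\Omega=\mathbf G(K)/\mathbf P(K)$ be as in Theorem~\ref{T:comin}. Then every $G$-invariant subgroup of $A[\Omega]$ is invariant under all permutations of $\Omega$. In particular, for every field $F$, the only proper non-zero submodule of $F[\Omega]$ consists of the combinations whose coefficients sum to zero.
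\end{corollary}

\begin{remark}
Special cases of the last assertion are known. For the projective line it is the case $\PGL_2$ of the theorem of Putman and Snowden \cite{PS} that the Steinberg representation is irreducible. See \cite{BR} for earlier results on Grassmannians and \cite{CD} for $K=\overline{\mathbb F}_q$.
\end{remark}

All these results follow from a statement about arbitrary measure preserving actions. We write $\I(H)$ for the $\sigma$-algebra of sets invariant under a group $H$.

\begin{theorem}\label{T:structure}
Let $K$ be countable, and let $(G,\Omega)$ be either $(\GL(V),\Sub(V))$ or a pair $(\mathbf G(K),\mathbf G(K)/\mathbf P(K))$ as in Theorem~\ref{T:comin}. Suppose that $G$ acts by measure preserving transformations on a Lebesgue probability space $(X,\mu)$. Let $\omega_1,\dots,\omega_k\in\Omega$ be distinct, and let $f_i\in L^\infty(\mu)$ be invariant under the stabilizer of $\omega_i$. Then
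\begin{equation}\label{E:main}
\int\prod_{i=1}^k f_i\,d\mu=\int\prod_{i=1}^k\E(f_i\mid\I(G))\,d\mu .
\end{equation}
\end{theorem}

\subsection{Proof strategy}
As in \cite{Je,Fr04}, we use invariance to replace one correlation by an average of correlations. On the projective line, the map $z\mapsto t/(x-z)$ sends distinct points $b_1,\dots,b_k$ to the points $t/(x-b_i)$. Averaging over $t$ gives a multiple ergodic average with linear iterates, which is controlled by the Host--Kra seminorms. An affine group allows nothing further, and this is why nilsystems occur there. Here the parameter $x$ is still free, and the functions $1/(x-b_i)$ are linearly independent. In Theorem~\ref{T:rational} we show that this eliminates all structured contributions. The proof uses the degree lowering method of Peluse and Prendiville \cite{Pe,PP}, in the ergodic form due to Frantzikinakis \cite{Fr23} and extended to abelian groups in \cite{BF}. For $K=\Q$, the case of the projective line could also be deduced from \cite{FrK} and \cite{Je}.

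It remains to pass from points on a line to arbitrary configurations. For subspaces of $V$ we argue by counting. A non-zero correlation would allow us to predict many independent variables from far fewer bits. This adapts the subsampling argument of Katz and Trevisan \cite{KT} for locally decodable codes. For cominuscule varieties we use a torus that moves the points along parabolas, together with a simple case of Bergelson's PET induction \cite{Be}.

\subsection{Further remarks and questions}
Our arguments do not reach all flag varieties, and we leave two questions open.

\begin{question}
Does Theorem~\ref{T:comin} hold for every maximal parabolic subgroup and in every characteristic?
\end{question}

Maximality is necessary, since a flag can inherit the label of one of its members. This suggests an analogue of the Aldous--Hoover theorem.

\begin{question}
Can every $\GL(V)$-invariant process on complete flags $W_1\subset\dots\subset W_{n-1}$ be represented as $\phi(\eta,\eta_{W_1},\dots,\eta_{W_{n-1}})$, with $\phi$ measurable and with $\eta$ and the $\eta_W$ i.i.d.?
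\end{question}

\subsection{Notation}
We write $\E_{t\in\Phi}$ for the average over a finite set $\Phi$, and $\mathcal C$ for complex conjugation. In Sections~\ref{S:back}--\ref{S:structure} the field $K$ is countable, $(\Phi_N)$ is a fixed F\o lner sequence in $(K,+)$, and $x\to\infty$ means that $x$ leaves every finite subset of $K$.

\section{Background in ergodic theory and algebraic groups}\label{S:back}

\subsection{Actions and seminorms}
Groups act on functions by $gf:=f\circ g^{-1}$. For an action of an additive group we denote these operators by $T^v$. Eigenfunctions are always taken to have modulus one. The van der Corput inequality states that, for bounded vectors $y_t$ in a Hilbert space and any finite non-empty $H\subset K$,
\begin{equation}\label{E:vdC}
\limsup_{N}\|\E_{t\in\Phi_N}y_t\|^2\le\E_{h,h'\in H}\limsup_N|\E_{t\in\Phi_N}\langle y_{t+h},y_{t+h'}\rangle| .
\end{equation}

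Consider an ergodic action of $(K,+)$. Put $\Delta_vf:=T^vf\cdot\bar f$, and $\Delta_h:=\Delta_{h_1}\cdots\Delta_{h_s}$ for $h\in K^s$. The seminorms of Host and Kra \cite{HK} (see \cite[Appendix A]{BTZ} for countable abelian groups) satisfy
\begin{equation}\label{E:semi}
\nn f_1=\Big|\int f\,d\mu\Big|,\qquad
\nn f_{s+1}^{2^{s+1}}=\lim_N\E_{v\in\Phi_N}\nn{\Delta_vf}_s^{2^s}.
\end{equation}
The function averaged here is a matrix coefficient of a unitary representation. By the mean ergodic theorem, the limit is therefore the same for all F\o lner sequences, and also if $v$ is replaced by $v-v'$ with $v,v'\in\Phi_N$.

We need two standard estimates. If $|f|\le1$, then Wiener's lemma gives
\begin{equation}\label{E:U2}
\nn f_2^4\le\sup_\chi\Big|\int f\chi\,d\mu\Big|^2,
\end{equation}
where $\chi$ ranges over the eigenfunctions. If $|f_i|\le1$ and $a_1,\dots,a_k\in K^\times$ are distinct, then
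\begin{equation}\label{E:linear}
\limsup_N\Big\|\E_{t\in\Phi_N}\prod_{i=1}^kT^{a_it}f_i\Big\|_{L^2(\mu)}\le\min_j\nn{f_j}_k .
\end{equation}
For $k=1$ this is the mean ergodic theorem. For $k>1$, apply \eqref{E:vdC}, compose with $T^{-a_it}$ for some $i\ne j$, and use the inductive hypothesis and \eqref{E:semi}. No constant depending on the $a_i$ arises, because $(a_j\Phi_N)$ is again a F\o lner sequence.

\subsection{The box inequality}
Let $H=H_1\times\dots\times H_s$ be a product of finite sets. For $h,h'\in H$ and $\epsilon\in\{0,1\}^s$, let $h^\epsilon$ have $j$-th coordinate $h_j$ if $\epsilon_j=0$, and $h'_j$ if $\epsilon_j=1$. Let $u_h$ and $b_{j,h}$ be functions bounded by $1$ on a probability space, where $b_{j,h}$ does not depend on $h_j$. Then $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{E:box}
\Big|\E_{h\in H}\int u_h\prod_{j=1}^sb_{j,h}\Big|^{2^s}\le\E_{h,h'\in H}\int\prod_{\epsilon\in\{0,1\}^s}\mathcal C^{|\epsilon|}u_{h^\epsilon}.
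\end{equation}

\subsection{Split groups}\label{SS:groups}
Let $G=\mathbf G(K)$, where $\mathbf G$ is $\GL(V)$ or a split simple adjoint group. Let $D$ be the group of $K$-points of a split maximal torus, let $U_\beta$ be the root groups, and let $B$ be generated by $D$ and the negative root groups. For a simple root $\alpha$, put $R_\alpha:=\langle B,U_\alpha\rangle$. Let $P_\alpha$ be the maximal parabolic subgroup generated by $B$ and the $R_\beta$ with $\beta\ne\alpha$ simple. We use the following facts. For the first two see \cite{Bo}, and for the third see \cite{Bo,ABS}.

\begin{enumerate}[(G1)]
\item The groups $R_\alpha$ generate $G$. If $s_\alpha$ is the simple reflection, then $U_\alpha\setminus\{1\}\subset Bs_\alpha B$. If $w=s_1\cdots s_m$ is a reduced expression, then $Bs_1B\cdots Bs_mB=BwB$.

\item One can identify $R_\alpha/B$ with $\P^1(K)$ so that the coset $B$ is $0$, the group $U_\alpha\cong(K,+)$ acts by translations, and $R_\alpha$ acts through a surjection onto $\PGL_2(K)$. Surjectivity holds because $\alpha(D)=K^\times$.

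\item Suppose that $\mathbf G$ is adjoint, that $P=P_\alpha$ is cominuscule, and that $\operatorname{char}K\ne2$. Let $L\subset P$ be the Levi subgroup containing $D$, and let $J$ be the product of the $U_\beta$ over the roots $\beta$ with $\alpha$-coefficient $1$. Then $J$ is a $K$-vector space, and conjugation makes it an irreducible module for the connected algebraic group underlying $L$. The set $JP$ is the set of $K$-points of a dense open subset of $\mathbf G$. The groups $G$ and $L$ are Zariski dense in the corresponding algebraic groups. If $\theta$ is the highest root, then $U_\theta$ is conjugate to $U_\alpha$ under $L$, and $\langle\beta,\theta^\vee\rangle\in\{0,1\}$ for every positive root $\beta\neq\theta$.
\end{enumerate}

For $G=\GL(V)$ we use the following description. Let $W=A\oplus Kw$ belong to $\Sub(V)$, let $p\notin W$, and write $V=W\oplus Kp\oplus C$. Consider the stabilizer of $W$, and the group of transvections
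\begin{equation}\label{E:transv}
w\mapsto w+vp\quad(v\in K),\qquad\text{identity on }A\oplus Kp\oplus C.
\end{equation}
This pair of groups is conjugate to $(P_\alpha,U_\alpha)$ for some simple root $\alpha$.

\section{Averages with rational iterates and independence along lines}

\subsection{A limit formula}

\begin{theorem}\label{T:rational}
Let $(T^v)_{v\in K}$ be an action of $(K,+)$ on a Lebesgue probability space $(X,\mu)$, and let $b_1,\dots,b_k\in K$ be distinct. Then for all $f_1,\dots,f_k\in L^\infty(\mu)$ we have
$$
\lim_{x\to\infty}\limsup_{N\to\infty}\Big\|\E_{t\in\Phi_N}\prod_{i=1}^kT^{t/(x-b_i)}f_i-\prod_{i=1}^k\E(f_i\mid\I(K))\Big\|_{L^2(\mu)}=0 .
$$
\end{theorem}

\begin{proof}
By the ergodic decomposition, Fatou's lemma and dominated convergence, we may assume that the action is ergodic. We may also assume that $k\ge2$. For $\lambda=(x,N)$ with $x\notin\{b_1,\dots,b_k\}$, put $a_i:=1/(x-b_i)$ and
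$$
A_\lambda(g_1,\dots,g_k):=\E_{t\in\Phi_N}\prod_{i=1}^kT^{a_it}g_i .
$$
Let $\mathcal F$ be the filter of sets that, for all but finitely many $x$, contain $(x,N)$ for all large $N$. We prove the following for $m=0,\dots,k$.

\smallskip
$(\mathrm P_m)$: \emph{If $g_1,\dots,g_k$ are bounded, $g_{m+1},\dots,g_k$ are eigenfunctions, and some $g_i$ has integral zero, then $A_\lambda(g_1,\dots,g_k)\to0$ in $L^2(\mu)$ along $\mathcal F$.}
\smallskip

The theorem follows from $(\mathrm P_k)$ by writing each $f_i$ as its integral plus a function of integral zero.

\smallskip
\emph{Step 1. The case $m=0$.}
The dual group $\widehat K$, written additively, is a $K$-vector space under $(a\zeta)(t):=\zeta(at)$. Let $\zeta_i\in\widehat K$ be the eigenvalue of $g_i$. By ergodicity some $\zeta_i$ is non-zero, so there is a $K$-linear map $\ell\colon\widehat K\to K$ that does not annihilate all the $\zeta_i$. If $\sum_ia_i\zeta_i=0$, then $\sum_i\ell(\zeta_i)/(x-b_i)=0$, and this holds for only finitely many $x$. For every other $x$, the function $A_\lambda$ is $\prod_ig_i$ times the average over $\Phi_N$ of a non-trivial character. Hence it tends to $0$ as $N\to\infty$.

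\smallskip
\emph{Step 2. A dual function.}
Let $m\ge1$ and assume $(\mathrm P_{m-1})$. It suffices to prove $(\mathrm P_m)$ when
\begin{equation}\label{E:other}
\int g_i\,d\mu=0\quad\text{for some }i\ne m .
\end{equation}
Indeed, otherwise $\int g_m\,d\mu=0$ and the eigenfunctions $g_i$ with $i>m$ are constant. Split each $g_i$ with $i<m$ into a constant and a function of integral zero. Every resulting term satisfies \eqref{E:other}, except for a multiple of $\E_{t\in\Phi_N}T^{a_mt}g_m$, which tends to $0$ by the mean ergodic theorem.

So assume \eqref{E:other} and $|g_i|\le1$, and put $u_\lambda:=A_\lambda(g_1,\dots,g_k)$. Suppose, for a contradiction, that $\lim_{\mathcal U}\|u_\lambda\|_2>0$ for some ultrafilter $\mathcal U\supset\mathcal F$. Define
$$
F_{\lambda,t}:=T^{-a_mt}\Big(u_\lambda\prod_{i\ne m}T^{a_it}\bar g_i\Big),\qquad F_\lambda:=\E_{t\in\Phi_N}F_{\lambda,t},
$$
and let $F$ be the weak limit of $F_\lambda$ along $\mathcal U$. Then $|F|\le1$, and for every bounded $\varphi$ we have
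\begin{equation}\label{E:dual}
\langle\varphi,F\rangle=\lim_{\mathcal U}\big\langle A_\lambda(g_1,\dots,g_{m-1},\varphi,g_{m+1},\dots,g_k),u_\lambda\big\rangle .
\end{equation}
Taking $\varphi=g_m$ shows that $F\ne0$. Taking $\varphi=F$ and using \eqref{E:linear} then shows that $\nn F_k>0$. If $\varphi$ is an eigenfunction, the right side of \eqref{E:dual} vanishes by \eqref{E:other} and $(\mathrm P_{m-1})$. Thus $\nn F_2=0$ by \eqref{E:U2}. Consequently there are $s\ge1$ and $\delta\in(0,1)$ with
$$
\nn F_{s+2}^{2^{s+2}}>2\delta,\qquad \nn F_{s+1}=0 .
$$

Put $\gamma:=\frac12(\delta^2/2)^{2^s}$. By iterating \eqref{E:semi} we find a box $H=\Phi_{N_1}\times\dots\times\Phi_{N_s}$ such that
\begin{equation}\label{E:choice}
\E_{h\in H}\nn{\Delta_hF}_2^4>2\delta,\qquad
\E_{h,h'\in H}\Big|\int\Delta_{h-h'}F\,d\mu\Big|^2<(\gamma\delta^2)^{2^s}.
\end{equation}
By \eqref{E:U2}, for a proportion at least $\delta$ of the $h\in H$ there is an eigenfunction $\chi_h$ with
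\begin{equation}\label{E:chi}
\int\Delta_hF\cdot\chi_h\,d\mu\ge\delta .
\end{equation}
Put $\chi_h:=0$ for the other $h\in H$.

\smallskip
\emph{Step 3. Relations among the $\chi_h$.}
Write $\sigma(h):=h_1+\dots+h_s$ and
$$
D_{h,h'}g:=\prod_\epsilon\mathcal C^{|\epsilon|}T^{\sigma(h^\epsilon)}g=T^{\sigma(h')}\Delta_{h-h'}g,\qquad
\chi_{h,h'}:=\prod_\epsilon\mathcal C^{|\epsilon|}\chi_{h^\epsilon}.
$$
Call $(h,h')$ \emph{resonant} if $\chi_{h,h'}$ is a constant of modulus one. For any other pair, $\chi_{h,h'}$ is either $0$ or an eigenfunction of integral zero.

The operator $D_{h,h'}$ is multiplicative, commutes with the action, and preserves the set of eigenfunctions. Hence
\begin{equation}\label{E:small}
\Big|\E_{t\in\Phi_N}\int D_{h,h'}F_{\lambda,t}\cdot\chi_{h,h'}\,d\mu\Big|
\le\big\|A_\lambda(D_{h,h'}\bar g_1,\dots,\chi_{h,h'},\dots,D_{h,h'}\bar g_k)\big\|_2 ,
\end{equation}
where $\chi_{h,h'}$ is in position $m$. Since $H$ is finite, $(\mathrm P_{m-1})$ gives a set $S\in\mathcal U$ such that \eqref{E:small} is at most $\gamma$ for all $\lambda\in S$ and all non-resonant pairs.

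By Mazur's lemma, some finite convex combination $F'$ of the $F_\lambda$ with $\lambda\in S$ satisfies $\|F-F'\|_2\le\delta^2/2$. We write $F'=\E_{\lambda,t}F_{\lambda,t}$ for the corresponding weighted average. The function $\Delta_hF$ is the product of $T^{\sigma(h)}F$ and of factors each of which is independent of some $h_j$. Replace this first factor by $T^{\sigma(h)}F'$. By \eqref{E:chi}, the quantity $\E_h\int\Delta_hF\cdot\chi_h\,d\mu$ still has modulus at least $\delta^2/2$ after the replacement. Apply \eqref{E:box} to the functions $T^{\sigma(h)}F_{\lambda,t}\cdot\chi_h$, on the product of $X$ with the space of pairs $(\lambda,t)$. We get
$$
2\gamma\le\E_{h,h'\in H}\,\E_{\lambda,t}\int D_{h,h'}F_{\lambda,t}\cdot\chi_{h,h'}\,d\mu .
$$
The non-resonant pairs contribute at most $\gamma$. So a proportion at least $\gamma$ of the pairs is resonant.

\smallskip
\emph{Step 4. Conclusion.}
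Fix $h'$ such that $(h,h')$ is resonant for a proportion at least $\gamma$ of the $h\in H$. For these $h$, inequality \eqref{E:chi} holds, and $\chi_h$ is a constant of modulus one times $\prod_{\epsilon\ne0}\mathcal C^{|\epsilon|+1}\chi_{h^\epsilon}$. Each factor of this product is independent of some $h_j$. Therefore there are functions $b_{j,h}$ as in \eqref{E:box} with
$$
\E_{h\in H}\Big|\int T^{\sigma(h)}F\prod_{j=1}^sb_{j,h}\,d\mu\Big|^2\ge\gamma\delta^2 .
$$
Write the square as an integral over $X\times X$ and apply \eqref{E:box}. This gives
$$
\E_{h,h'\in H}\Big|\int D_{h,h'}F\,d\mu\Big|^2\ge(\gamma\delta^2)^{2^s},
$$
which contradicts \eqref{E:choice}.
\end{proof}

\subsection{Independence along a line}
In this subsection $G$ is any of the groups of Section~\ref{SS:groups}, acting on $(X,\mu)$, and $\alpha$ is a simple root.

\begin{lemma}\label{L:mean}
If $f\in L^2(\mu)$ is $P_\alpha$-invariant, then $\E(f\mid\I(U_\alpha))=\E(f\mid\I(G))$.
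\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of $B$-invariant functions in $L^2(\mu)$. For a simple root $\beta$, let $E_\beta$ be the orthogonal projection of $\mathcal H$ onto the $R_\beta$-invariant functions.

Let $\varphi\in\mathcal H$. Since $R_\beta$ is $2$-transitive on $R_\beta/B$, the vectors $g\varphi$ with $gB\in R_\beta/B$ have equal norms and equal pairwise inner products. So their averages over $n$ distinct cosets converge as $n\to\infty$, to a limit that does not depend on the choice of the cosets. This limit is $R_\beta$-invariant, and hence equals $E_\beta\varphi$. In particular, $E_\beta\varphi=\E(\varphi\mid\I(U_\beta))$ by the mean ergodic theorem. Moreover, $E_\beta\varphi$ is a limit of convex combinations of vectors $g\varphi$ with $g\in Bs_\beta B$.

If $w=s_{\beta_1}\cdots s_{\beta_m}$ is reduced, then (G1) gives
$$
\langle E_{\beta_1}\cdots E_{\beta_m}\varphi,\varphi'\rangle=\langle w\varphi,\varphi'\rangle,\qquad\varphi,\varphi'\in\mathcal H .
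$$
Thus, for $\beta\ne\alpha$, the two alternating products of $E_\alpha$ and $E_\beta$ of length $m$ coincide, where $m$ is the order of $s_\alpha s_\beta$. Let $\mathcal H_0$ be the orthogonal complement of the intersection of the ranges of $E_\alpha$ and $E_\beta$. Both projections preserve $\mathcal H_0$. The common product takes values in both ranges, so it vanishes on $\mathcal H_0$. The self-adjoint operator $E_\alpha E_\beta E_\alpha$ is therefore nilpotent on $\mathcal H_0$, and hence zero there. It follows that $E_\beta E_\alpha=0$ on $\mathcal H_0$, so $E_\alpha$ and $E_\beta$ commute.

Since $E_\beta f=f$ for all $\beta\ne\alpha$, the function $E_\alpha f$ is fixed by all the projections. By (G1) it is $G$-invariant, which proves the lemma.
\end{proof}

\begin{proposition}\label{P:line}
If the action of $G$ is ergodic, then the $\sigma$-algebras $u\,\I(P_\alpha)$, $u\in U_\alpha$, are independent.
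\end{proposition}

\begin{proof}
Denote the action of $U_\alpha\cong K$ by $T^v$. Let $b_1,\dots,b_k\in K$ be distinct, and let $f_1,\dots,f_k$ be bounded and $P_\alpha$-invariant. Let $t\ne0$ and $x\notin\{b_1,\dots,b_k\}$. By (G2), some $g\in R_\alpha$ induces the map $z\mapsto t/(x-z)$. As $f_i$ is $B$-invariant, we have $gT^{b_i}f_i=T^{t/(x-b_i)}f_i$, and so
$$
\int\prod_{i=1}^kT^{b_i}f_i\,d\mu=\int\prod_{i=1}^kT^{t/(x-b_i)}f_i\,d\mu .
$$
Average over $t\in\Phi_N\setminus\{0\}$, let $N\to\infty$, and then let $x\to\infty$. By Theorem~\ref{T:rational}, the left side equals $\int\prod_i\E(f_i\mid\I(U_\alpha))\,d\mu$. By Lemma~\ref{L:mean}, this is $\prod_i\int f_i\,d\mu$.
\end{proof}

\section{The structure of actions of projective groups}\label{S:structure}

This section contains the proof of Theorem~\ref{T:structure}. By the ergodic decomposition, it suffices to treat ergodic actions. For these, \eqref{E:main} says that the $\sigma$-algebras $\I_\omega$ of sets invariant under the stabilizer of $\omega$, for $\omega\in\Omega$, are independent.

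\subsection{Subspaces of a vector space}
Let $G=\GL(V)$ act ergodically. If $f$ is $\I_W$-measurable and $Z=gW$, then $gf$ depends only on $f$ and $Z$. We denote it by $f^Z$. We first need large subsets of $K$ that grow little under prescribed linear forms.

\begin{lemma}\label{L:growth}
Let $C\subset K$ be finite, $d\in\N$ and $\varepsilon>0$. There are arbitrarily large finite sets $\Phi\subset K$ containing $0$ such that $|c_1\Phi+\dots+c_d\Phi|\le|\Phi|^{1+\varepsilon}$ for all $c_1,\dots,c_d\in C$.
\end{lemma}

\begin{proof}
We may enlarge $C$, so that it contains $0$ and $1$ and is as large as we wish. Let $S_n$ be the set of sums of $d^n$ products of $n$ elements of $C$. Then $C\subset S_n$ and $c_1S_n+\dots+c_dS_n\subset S_{n+1}$. Moreover, $\log|S_n|\le(n+1)^{|C|}\log(d^n+1)$ grows polynomially. So $\log|S_{n+1}|\le(1+\varepsilon)\log|S_n|$ for some $n$, and we take $\Phi:=S_n$.
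\end{proof}

For $1\le r<\dim V$, consider the following property.

\smallskip
$(\mathrm H_r)$: \emph{If $\dim W=r$ and $p\notin W$, then the $\sigma$-algebras $\I_Z$ are independent as $Z$ ranges over the hyperplanes of $W\oplus Kp$ that do not contain $p$.}

\begin{proposition}\label{P:transfer}
Assume $(\mathrm H_r)$. Let $\dim W=r$, and let $W_1,\dots,W_k\in\Sub(V)\setminus\{W\}$ have dimension at most $r$. Then $\I_W$ is independent of $\I_{W_1}\vee\dots\vee\I_{W_k}$.
\end{proposition}

\begin{proof}
Let $f\colon X\to[-1,1]$ be $\I_W$-measurable with integral zero, and let $f_i$ be the indicator of a set in $\I_{W_i}$. We must show that $c:=\int f\prod_if_i\,d\mu$ vanishes. Order the subspaces so that $\dim W_i=r$ exactly for $i\le l$, where $0\le l\le k$.

\smallskip
\emph{Step 1. A family of copies of the configuration.}
A vector space over an infinite field is not a finite union of proper subspaces. So we can choose $p\in V$ outside $W$ and all the $W_i$. Since $W_i\not\subset W$ for $i\le l$, we can also choose a hyperplane $E\supset W$ that contains neither $p$ nor any $W_i$ with $i\le l$.

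Put $W_0:=W$, and let $E_i$ be the projection of $W_i$ to $E$ along $Kp$. For $\psi\in E^*$ let
$$
W_i[\psi]:=\{e+\psi(e)p\colon e\in E_i\}.
$$
Then $W=W_0[0]$, and $W_i=W_i[\psi_i]$ for some $\psi_i\in E^*$. For $1\le i\le l$, the form $\psi_i$ does not vanish identically on $E_i$. For $t\ne0$, the element of $G$ given by $e+vp\mapsto e+(\psi(e)+tv)p$ sends $W$ to $W_0[\psi]$ and $W_i$ to $W_i[\psi+t\psi_i]$. Hence
\begin{equation}\label{E:copies}
c=\int f^{W_0[\psi]}\prod_{i=1}^kf_i^{W_i[\psi+t\psi_i]}\,d\mu,\qquad\psi\in E^*,\ t\in K^\times .
\end{equation}

Choose $\vartheta_1,\dots,\vartheta_r\in E^*$ that restrict to a basis of $W^*$. For a set $\Phi\subset K$ of size $M$ containing $0$, put
$$
\Psi:=\Phi\vartheta_1+\dots+\Phi\vartheta_r,\qquad Y_i:=\{W_i[\psi+t\psi_i]\colon\psi\in\Psi,\ t\in\Phi\}.
$$
By $(\mathrm H_r)$, the $M^r$ functions $f^{W_0[\psi]}$ with $\psi\in\Psi$ are independent. An element of $Y_i$ is determined by the values of $\psi+t\psi_i$ on a fixed basis of $E_i$. Each of these values lies in a set $c_1\Phi+\dots+c_{r+1}\Phi$ whose coefficients do not depend on $\Phi$. So Lemma~\ref{L:growth}, with $\varepsilon:=1/(4kr)$, provides arbitrarily large sets $\Phi$ with
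\begin{equation}\label{E:Y}
|Y_i|\le M^{(1+\varepsilon)\dim W_i},\qquad i=1,\dots,k .
\end{equation}
Averaging \eqref{E:copies}, we get
\begin{equation}\label{E:Q}
c=\int\E_{\psi\in\Psi}\,f^{W_0[\psi]}Q_\psi\,d\mu,\qquad
Q_\psi:=\E_{t\in\Phi\setminus\{0\}}\prod_{i=1}^kf_i^{W_i[\psi+t\psi_i]} .
\end{equation}

\smallskip
\emph{Step 2. Subsampling.}
Let $\rho:=M^{-1/(2k)}$. For $i\le l$, form $Y_i'$ by keeping each element of $Y_i$ with probability $\rho$, independently for all $i$ and all elements. For $i>l$, put $Y'_i:=Y_i$. By \eqref{E:Y}, the expected value of $b:=\sum_i|Y_i'|$ is at most $kM^{r-1/(4k)}$.

Define $\widetilde Q_\psi$ like $Q_\psi$, but multiply the term $t$ by $\rho^{-l}$ if $W_i[\psi+t\psi_i]\in Y'_i$ for all $i$, and by $0$ otherwise. For fixed $\psi$ and $i\le l$, the map $t\mapsto W_i[\psi+t\psi_i]$ is injective. So for fixed $\psi$ these weights are independent, with mean $1$ and variance at most $\rho^{-l}\le M^{1/2}$. At every point of $X$, the expected value of $|\widetilde Q_\psi-Q_\psi|^2$ is therefore at most $M^{1/2}/(M-1)$.

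Put $Q'_\psi:=\min(\widetilde Q_\psi,1)$. Since $0\le Q_\psi\le1$, truncation does not increase the error. By Markov's inequality we can fix the sets $Y_i'$ so that
\begin{equation}\label{E:sample}
b\le3kM^{r-1/(4k)},\qquad\int\E_{\psi\in\Psi}|Q'_\psi-Q_\psi|\,d\mu=O(M^{-1/4}).
\end{equation}

\smallskip
\emph{Step 3. Counting.}
The vector $(Q'_\psi)_{\psi\in\Psi}$ is determined by the $b$ bits $f_i^Z$ with $Z\in Y'_i$. Hence it takes values in a fixed set $\mathcal Q\subset[0,1]^\Psi$ of size at most $2^b$. By Hoeffding's lemma and the usual bound for the maximum of subgaussian variables,
$$
\int\max_{q\in\mathcal Q}\big|\E_{\psi\in\Psi}\,f^{W_0[\psi]}q_\psi\big|\,d\mu\le\Big(\frac{2\log 2^{b+1}}{M^r}\Big)^{1/2}.
$$
Together with \eqref{E:Q} and \eqref{E:sample}, this gives $|c|=O_k(M^{-1/(8k)})$. Letting $M\to\infty$, we obtain $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:structure} for $\Sub(V)$]
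Property $(\mathrm H_1)$ follows from Proposition~\ref{P:line} and \eqref{E:transv}. By Proposition~\ref{P:transfer}, identity \eqref{E:main} thus holds when all the subspaces are one-dimensional. This is so for every $V$ and, by the ergodic decomposition, for every action of $\GL(V)$.

Now consider an ergodic action and any $r$. Let $\dim W=r$, $p\notin W$ and $V':=W\oplus Kp$. Embed $\GL(V')$ in $G$ by choosing a complement of $V'$. Let $Z_1,\dots,Z_k$ be distinct hyperplanes of $V'$, and let $f_i$ be bounded and $\I_{Z_i}$-measurable. Hyperplanes of $V'$ correspond to one-dimensional subspaces of its dual, so the case just proved gives
$$
\int\prod_if_i\,d\mu=\int\prod_i\E\big(f_i\mid\I(\GL(V'))\big)\,d\mu .
$$
For each $i$, the group $\GL(V')$ contains a group \eqref{E:transv} associated with $Z_i$. By Lemma~\ref{L:mean}, each conditional expectation on the right is therefore constant. This proves $(\mathrm H_r)$.

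Finally, given distinct subspaces, apply Proposition~\ref{P:transfer} to one of largest dimension, and use induction on their number.
\end{proof}

\subsection{Cominuscule varieties}
Assume that $\operatorname{char}K\ne2$. Let a finite-dimensional $K$-vector space $J$ act on $(X,\mu)$, and fix a non-zero $e\in J$. Call $f\in L^\infty(\mu)$ \emph{free} if it has integral zero and the functions $T^{ve}f$, $v\in K$, are independent. Every translate of a free function is free.

\begin{lemma}\label{L:PET}
For $0\le j\le k$, let $q_j(t):=t^2a_je+tb_j$, where $a_j\in K$ and $b_j\in J$. Suppose that for every $j\ne0$ with $a_j=a_0$ we have $b_j-b_0\in K^\times e$. If $g_0$ is free and $g_1,\dots,g_k$ are bounded, then
$$
\lim_N\E_{t\in\Phi_N}\int\prod_{j=0}^kT^{q_j(t)}g_j\,d\mu=0 .
$$
\end{lemma}

\begin{proof}
We may assume that $|g_j|\le1$. By multiplying functions together, we may assume that the $q_j$ are distinct. Subtracting one polynomial of the same form from all the $q_j$ changes neither the hypothesis nor the integral.

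Suppose first that all the $a_j$ are equal. After a subtraction we have $q_j(t)=c_jte$, with distinct non-zero $c_j\in K$. Consider the action of $Ke$. For $h\in K^{k+1}$ we have $\int\Delta_hg_0\,d\mu=0$ unless a non-empty subsum of $h$ vanishes, because $g_0$ is free. Take iterated averages over the coordinates of $h$ and use \eqref{E:semi}. We find that $\nn{g_0}_{k+1}=0$ on almost every ergodic component. The conclusion now follows from \eqref{E:linear}.

In general, group the polynomials with $a_j\ne a_0$ into classes according to $a_j$. We use lexicographic induction on the number of classes and the size of a smallest class. Suppose that $q_k$ lies in a smallest class, and subtract it from all the polynomials. Then $q_k=0$ and $a_0\ne0$. By the Cauchy--Schwarz inequality and \eqref{E:vdC}, it suffices to show that
$$
\lim_N\E_{t\in\Phi_N}\int\prod_{j=0}^{k-1}T^{q_j(t+h)}g_j\cdot T^{q_j(t+h')}\bar g_j\,d\mu=0
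$$
whenever $h-h'$ lies outside a certain finite set. We have
$$
q_j(t+h)=q_j(t)+2a_jh\,te+q_j(h).
$$
Absorbing the constant terms into the functions, we get an average of the same form. We distinguish the polynomial $q_0(t)+2a_0h\,te$, which carries the free function $T^{q_0(h)}g_0$. Every other polynomial with leading coefficient $a_0$ differs from it by $t$ times one of
$$
2a_0(h'-h)e,\qquad b_j-b_0,\qquad b_j-b_0+2a_0(h'-h)e,
$$
where $j\ne0$ and $a_j=a_0$. These vectors lie in $K^\times e$ for all but finitely many values of $h'-h$, so the hypothesis is preserved. No new class has appeared. After equal polynomials are merged, the class with leading coefficient $0$ has lost one member. The inductive hypothesis therefore applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:structure} for cominuscule varieties]
We use the notation of (G3), and write $o\in\Omega$ for the coset $P$. Let $e$ span $U_\theta\subset J$, and let $a\colon J\to K$ be the corresponding root coordinate. By multilinearity it suffices to show that $\int\prod_if_i\,d\mu=0$ when $\int f_1\,d\mu=0$.

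We are free to move the points $\omega_i$ by a common element of $G$. By Zariski density of $G$, we may assume that $\omega_i=v_io$, with distinct $v_i\in J$. For $v\neq0$, the regular function $g\mapsto a(gv)$ on the Levi subgroup is not identically zero, since $J$ is irreducible. By Zariski density of $L$, we may thus also assume that the numbers $a_i:=a(v_i)$ are distinct.

The functions $F_i:=T^{-v_i}f_i$ are $P$-invariant. Since $U_\theta$ is conjugate to $U_\alpha$ under $L\subset P$, Proposition~\ref{P:line} shows that $F_1$ is free. Write $v_i=a_ie+b_i+c_i$, where $b_i$ and $c_i$ have weights $1$ and $0$ for $\theta^\vee$. For $t\ne0$ the element $\theta^\vee(t)$ lies in $P$. Applying it to the integrand gives
$$
\int\prod_{i=1}^kf_i\,d\mu=\int\prod_{i=1}^kT^{t^2a_ie+tb_i}(T^{c_i}F_i)\,d\mu .
$$
Average over $t\in\Phi_N\setminus\{0\}$. By Lemma~\ref{L:PET} the right side tends to $0$, so the left side vanishes.
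\end{proof}

\section{Proof of Theorems~\ref{T:Grass} and~\ref{T:comin} and of their corollaries}

\subsection{Proof of Theorems~\ref{T:Grass} and~\ref{T:comin}}
Let $(\omega_1,\dots,\omega_k)$ and $(\omega_1',\dots,\omega_k')$ be tuples of distinct indices, with $\omega_i'\in G\omega_i$ for each $i$. We must show that the process has the same law on both tuples. All these indices are defined over a countably infinite subfield of $K$. Restricting the process and the group to this subfield, we may assume that $K$ is countable.

Apply Theorem~\ref{T:structure} to the law of the process and to $f_i:=\varphi_i(\xi_{\omega_i})$, where the $\varphi_i$ are bounded and measurable. The function $\E(f_i\mid\I(G))$ does not change when $\omega_i$ is replaced by $\omega'_i$. By \eqref{E:main} the two laws agree. The assertions about mixtures then follow from de Finetti's theorem.\qed

\subsection{Proof of Corollary~\ref{C:order}}
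The deduction is similar to the one in \cite{JT}. We may assume that $K$ is countable and that the law of the order is ergodic. Call three points \emph{generic} if they are distinct (when $\dim V=2$) or not collinear (when $\dim V\ge3$). The group is transitive on ordered generic triples. So each point of such a triple is the largest of the three with probability $1/3$.

Let $(y_j)$ be a sequence of distinct points any three of which are generic. When $\dim V\ge3$ one can take points on a conic. Let $(y_j')$ be another such sequence, and fix a point $x$. Only $O(n+n')$ of the triples $(x,y_i,y'_j)$ with $i\le n$ and $j\le n'$ fail to be generic. Computing inner products, we see that the limit
$$
\eta_x:=\lim_{n\to\infty}\E_{j\le n}\mathbf 1_{y_j<x}
$$
exists in $L^2$, does not depend on the sequence, and satisfies $\E\,\eta_x^2=1/3$. Hence $g\eta_x=\eta_{gx}$. By Theorem~\ref{T:structure}, the $\eta_x$ are i.i.d., with some law $\nu$. Moreover, $x<x'$ implies $\eta_x\le\eta_{x'}$ almost surely. It remains to show that $\nu$ has no atoms.

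For bounded $\varphi$, the quantity $\E(\mathbf 1_{y<x}\,\varphi(\eta_x))$ does not depend on $y\ne x$, so it equals $\E(\eta_x\varphi(\eta_x))$. We can also compute it by separating the events $\eta_y<\eta_x$ and $\eta_y=\eta_x$, and using an element of the group that exchanges $x$ and $y$. Comparing the two expressions gives
$$
\eta_x=\nu([0,\eta_x))+\tfrac12\nu(\{\eta_x\})\quad\text{almost surely}.
$$
If $\tau$ is independent and uniform on $[-\frac12,\frac12]$, then $\eta_x+\tau\,\nu(\{\eta_x\})$ is therefore uniform on $[0,1]$. Taking second moments, we get $\frac13=\frac13+\frac1{12}\E\big(\nu(\{\eta_x\})^2\big)$. So $\nu$ has no atoms, and the order is the one induced by continuous i.i.d.\ labels.\qed

\subsection{Proof of Corollary~\ref{C:module}}
Let $M$ be a $G$-invariant subgroup of the discrete group $A[\Omega]$. Let $(\zeta_\omega)_{\omega\in\Omega}$ be distributed according to the Haar measure of its annihilator in the compact group $\widehat A^{\,\Omega}$. For $m=\sum_{i=1}^ka_i[\omega_i]$, the expectation of $\prod_i\zeta_{\omega_i}(a_i)$ is $1$ if $m\in M$, and $0$ otherwise. The process $\xi_\omega:=(\zeta_\omega(a_1),\dots,\zeta_\omega(a_k))$ is $G$-invariant, and hence exchangeable. So membership of $m$ in $M$ is preserved by all permutations of $\Omega$.

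Now let $M$ be a non-zero submodule of $F[\Omega]$, and let $0\ne m\in M$. Transpose a point $\omega$ in the support of $m$ with a point $\omega'$ outside it, and subtract. This shows that $[\omega]-[\omega']\in M$. Hence $M$ contains all combinations whose coefficients sum to zero, and these form a subspace of codimension one.\qed

\end{document}
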